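\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\CB}{CB}
\DeclareMathOperator{\PD}{PD}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\HH}{H}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
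\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}

\title{High-dimensional cohomology of subgroups of small index in $\SL_n(\Z)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite index subgroup $\Gamma\le\SL_n(\Z)$ has no rational cohomology above degree $\binom n2$. We prove that if $n$ is large and the index is at most $2^{n^2/400}$, then the rational cohomology also vanishes in the top $c\sqrt n/\log n$ degrees. The exponent $n^2$ is optimal. The result holds integrally for homology with Steinberg coefficients, and it applies to Hecke congruence subgroups of exponentially large level. The proof gives a form of Rognes' connectivity conjecture with a polynomial range, over $\Z$ and over all Euclidean imaginary quadratic rings of integers.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Gamma$ be a finite index subgroup of $\SL_n(\Z)$, for instance the \emph{Hecke congruence subgroup}
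\[\Gamma_{0,n}(N)=\{g\in\SL_n(\Z)\mid ge_1\in\Z e_1+N\Z^n\}.\]
Write $\St_n$ for the Steinberg module with integer coefficients. Borel--Serre duality \cite{BS} gives
\[\HH^{\binom n2-i}(\Gamma;\Q)\cong\HH_i(\Gamma;\St_n)\otimes\Q,\]
and this group is called the codimension-$i$ cohomology of $\Gamma$. We study which subgroups $\Gamma$ have no cohomology in small codimension.

For $\Gamma=\SL_n(\Z)$, Church--Farb--Putman \cite{CFP} conjectured vanishing for $n\ge i+2$. The cases $i=0,1,2$ are due to Lee--Szczarba \cite{LS}, Church--Putman \cite{CP} and Br\"uck--Miller--Patzt--Sroka--Wilson \cite{BMPSW}. Deng \cite{Deng} has announced a proof for all $i$ using automorphic forms. For $\Gamma_{0,n}(p)$, Abdelnaim \cite{Ab} treated codimension $0$, and Abdelnaim--Miller \cite{AM} proved vanishing in codimension $1$ for $n\ge4p+5$ and in codimension $2$ for $n\ge 7p+8$. On the other hand, the principal congruence subgroup of level $3$ has cohomology in codimension $0$ for every $n$ \cite{LS}. Abdelnaim--Miller record the expectation that extra vanishing occurs for ``large'' subgroups and fails for ``small'' ones.

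Less is known about the integral groups $\HH_i(\Gamma;\St_n)$. For $\SL_n(\Z)$, the vanishing theorems of \cite{LS,MNP,MPP} cover $i\le2$. The proposed route to higher degrees goes through the \emph{common basis complex} $\CB_n(R)$. Its simplices are the sets of proper nonzero summands of $R^n$ that are spanned by subsets of a single basis.

\begin{conjecture}[Rognes \cite{Ro}]\label{conj}
If $R$ is Euclidean, then $\CB_n(R)$ is $(2n-4)$-connected.
\end{conjecture}

By Miller--Patzt--Wilson \cite{MPW}, this amounts to Koszulness of the Steinberg monoid. It is open for $\Z$. Br\"uck--Miller--Piterman \cite{BMP} disproved it for fifteen quadratic rings, among them the integers of $\Q(\sqrt d)$ for $d=-2,-7,-11$, and asked for a replacement.

Throughout the paper, $R$ is either $\Z$ or the ring of integers of $\Q(\sqrt d)$ with $d\in\{-1,-2,-3,-7,-11\}$. We fix $k\ge1$, and $C$ denotes a sufficiently large absolute constant. Our main result shows that a bound on the index alone forces vanishing.

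\begin{atheorem}\label{thmA}
Let $\Gamma\le\SL_n(R)$ have index $m$. Then $\HH_i(\Gamma;\St_n)=0$ for all $i\le k$, provided that
\[n\ge Ck^2\log^2(2k)+18\sqrt{\log_2m}.\]
\end{atheorem}

So for large $n$, every subgroup of $\SL_n(\Z)$ of index at most $2^{n^2/400}$ has no rational cohomology in codimensions up to $c\sqrt n/\log n$, where $c>0$ is absolute. The level $3$ subgroup has index less than $3^{n^2}$. Hence the least index of a subgroup with rational cohomology in degree $\binom n2$ is $\exp(\Theta(n^2))$. Since the theorem is integral, the same vanishing holds with coefficients in $\mathbb F_\ell$ for all primes $\ell>n+1$. Moreover, integral cohomology agrees with Farrell cohomology in these degrees (see \cite[Chapter X]{Brown}).

For Hecke congruence subgroups, the range takes the following form.

\begin{atheorem}\label{thmB}
Let $N\ge1$. Then $\HH_i(\Gamma_{0,n}(N);\St_n)=0$ for all $i\le k$, provided that
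\[n\ge Ck^2\log^2(2k)+4\log_2N.\]
\end{atheorem}

The method also yields a replacement for Conjecture~\ref{conj}, which applies to three rings where the conjecture is false. Let $C_*(n)$ be the bar complex of \cite{MNP}. Here $C_p(n)$ is the sum of the groups $\St(M_0)\otimes\dots\otimes\St(M_p)$ over all ordered decompositions $R^n=M_0\oplus\dots\oplus M_p$ with nonzero summands. Its exactness in degrees at most $2$ for $R=\Z$ and $n\geq 4$, proved in \cite{MPP}, is the input to \cite{AM}.

\begin{atheorem}\label{thmC}
If $n\ge Ck^2\log^2(2k)$, then $\CB_n(R)$ is $(n+k-2)$-connected and $\HH_i(C_*(n))=0$ for $i\le k$.
\end{atheorem}

Over $\Z$ the conjectured ranges are linear in $k$, and we do not reach them. For the rational cohomology of $\SL_n(\Z)$ itself, Deng's range is better than ours. The constant $C$ is effective but large, so the bounds of \cite{AM} remain better for small primes.

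\subsection*{Proof strategy.}
All three theorems come from exactness, in a range, of a complex that splits lines off $R^n$ (Theorem~\ref{exact}). It is a variant of a Koszul complex from \cite{MNP}. We build a resolution of $\St_n$ out of vectors and lattice simplices, and filter it by its largest determinant. Graded pieces of large determinant are killed by a many-parameter version of the Ash--Rudolph algorithm \cite{AR}. As in Barvinok's algorithm \cite{Ba}, the reducing vectors come from a volume count. Graded pieces of small determinant are handled by the pigeonhole principle for subset sums. The lattice simplices encode the relation among the vertex cones of a simplex, familiar from Brion's formula \cite{Brion}. They let us use a long subset sum in one step without increasing the largest determinant, and this is what makes the range polynomial.

We then show that a subgroup of small index contains a large group of transvections. A spectral sequence argument in the style of \cite{APS,MNP,AM} finishes the proof.

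\section{Construction of a resolution}

Let $\K\subset\mathbb C$ be the fraction field of $R$. Every element of $\K$ lies within distance $\mu=0.91$ of $R$, since the largest covering radius among our six rings is $3/\sqrt{11}$. Let $M$ be a free $R$-module of rank $n$. A \emph{line} is a summand of rank one. We write $\St(M)$ for the reduced integral homology of the Tits building of $M$ in degree $n-2$, with $\St(0)=\Z$.

A complex is \emph{$k$-acyclic} if its homology vanishes in degrees at most $k$. We often filter a complex by a function from its basis to a well-ordered set that the differential does not increase. If every graded piece is $k$-acyclic, then so is the complex.

Let $\widetilde{\Sh}(M)$ be the exterior algebra over $\Z$ on symbols $[\ell]$, one for each line, with differential $d[\ell]=1$. It is acyclic if $M\ne0$. Let $\Sh(M)$ be its quotient by the monomials whose lines do not span $M\otimes\K$. We regrade $\Sh(M)$ so that a monomial with $n+i$ factors has degree $i$.

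\begin{theorem}[{\cite{LS}; see also \cite[Section 2]{AMP}}]
The complex $\Sh(M)$ is a resolution of $\St(M)$. Multiplication of monomials induces the product $\St(M)\otimes\St(M')\to\St(M\oplus M')$.
\end{theorem}

\begin{definition}
Let $A\subset M$ and $B\subset M^*$ be submodules of finite index, and put $\iota(A,B)=[M:A][M^*:B]$. A \emph{splitting} is a pair $(\sigma,W)$, where $\sigma$ is a set of lines with $M=W\oplus\bigoplus_{\ell\in\sigma}\ell$, such that each $\ell\in\sigma$ lies in $A$ and each projection $M\to\ell\cong R$ lies in $B$. Define
\[\cK_p(M;A,B)=\bigoplus_{(\sigma,W),\ |\sigma|=p}\St(W),\qquad \partial(\sigma,x)=\sum_{\ell\in\sigma}(\sigma\setminus\ell,[\ell]x).\]
\end{definition}

We fix the following constants. Put $\eps=1/(20(k+1)^2)$, and let $D$ be the least positive multiple of $4$ with
\[2^{D/2}>2D(1+4D/\eps)^{6k}.\]
Then put
\[r=(3k+1)(D+1),\qquad V=(4D/\eps)^{2(r+2kD)},\qquad n_0=4\log_2V+(4k+2)D+1.\]
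We have $D=O(k\log(2k))$, and so $n_0=O(k^2\log^2(2k))$.

\begin{theorem}\label{exact}
If $n\ge n_0+4\log_2\iota(A,B)$, then $\cK_*(M;A,B)$ is $k$-acyclic.
\end{theorem}

Replacing each $\St(W)$ by $\Sh(W)$ gives a double complex. Its total complex $\cK(\Sh)$ is quasi-isomorphic to $\cK_*(M;A,B)$. Call a line $\ell$ in a spanning set of lines $S$ \emph{free} if there is a splitting $(\{\ell\},W)$ with all other lines of $S$ in $W$. Let $\overline{\Sh}(M)$ be the quotient of $\Sh(M)$ by the monomials with a free line.

\begin{lemma}\label{koszul}
The projection $\cK(\Sh)\to\overline{\Sh}(M)$ is a quasi-isomorphism.
\end{lemma}
\begin{proof}
The complex $\cK(\Sh)$ has a basis of pairs $(S,\sigma)$, where $S$ spans $M\otimes\K$ and $\sigma$ is any set of free lines of $S$. Filter by $|S|$. Up to signs and a shift, the graded piece for $S$ is the augmented chain complex of the simplex on its free lines. This is acyclic unless $S$ has no free line.
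\end{proof}

We now construct a second resolution. Let $Y$ be a free $R$-module of countably infinite rank, and let $\pi\colon M\oplus Y\to M$ be the projection.

\begin{definition}
A \emph{piece} of dimension $b$, where $1\le b\le D$, is a set of $b+1$ affinely independent points of $M\oplus Y$ with distinct images under $\pi$, taken up to translation. Its \emph{edges} are the differences of its vertices, and its \emph{span} is the $R$-module they generate. We call it a \emph{vector} if $b=1$, and identify it with its edge $\pm v$. We call it a \emph{simplex} if $b\ge2$. A \emph{cell} is a finite set of pieces whose spans are linearly independent. The span of a cell is the direct sum of these spans.
\end{definition}

Attach a symbol $[v]=[-v]$ of degree $1$ to each vector. Attach a symbol $\langle P\rangle$ of degree $b+1$, alternating in the vertices, to each simplex $P=(p_0,\dots,p_b)$. The \emph{cone} of $P$ at $p_i$ is the set of vectors $p_l-p_i$ with $l\neq i$. Put
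\[\omega(P)=\sum_i(-1)^i\prod_{l\ne i}[p_l-p_i],\qquad d[v]=1,\qquad d\langle P\rangle=\omega(P)+\sum_l(-1)^l\langle P\setminus p_l\rangle,\]
with the convention $\langle p_0,p_1\rangle=0$. In the free graded-commutative algebra on these symbols, $\omega(p_0,p_1)=0$ and $d\omega(P)=-\sum_l(-1)^l\omega(P\setminus p_l)$. Hence $d^2=0$.

The cells, viewed as monomials, span a subcomplex $\widetilde\cG(M)$. Let $\cG(M)$ be its quotient by the cells whose span has image of rank less than $n$ under $\pi$, with degrees lowered by $n$. We use the same $Y$ for all summands $W$ of $M$.

\begin{lemma}\label{theta}
There is a multiplicative chain map $\theta\colon\widetilde\cG(M)\to\widetilde{\Sh}(M)$ that sends $[v]$ to the line through $\pi v$. For each summand $W$, it carries $\widetilde\cG(W)$ into $\widetilde{\Sh}(W)$ and induces a quasi-isomorphism $\cG(W)\to\Sh(W)$.
\end{lemma}
\begin{proof}
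Let $W_P$ be the smallest summand containing the image of the span of $P$. By induction on the dimension, choose $\theta\langle P\rangle$ in the acyclic complex $\widetilde{\Sh}(W_P)$ with boundary $\theta d\langle P\rangle$.

If $W\ne0$, then $\widetilde\cG(W)$ is acyclic. Indeed, a cycle $z$ equals $d([w+y]z)$, where $0\neq w\in W$ and $y$ is a basis vector of $Y$ not involved in $z$. Now filter $\widetilde\cG(W)$ and $\widetilde{\Sh}(W)$ by the rank of the summand of $W$ that is spanned. The map on graded pieces is the sum of the maps $\cG(U)\to\Sh(U)$ over summands $U\subset W$. By induction on rank, these are quasi-isomorphisms for $U\neq W$. So the remaining one is too.
\end{proof}

\begin{definition}
A \emph{flat} of a cell is obtained by choosing a nonempty face of each piece and adding the spans of these faces. A flat $F$ is \emph{basic} if it has rank $n$ and $\pi|_F$ is injective. Its \emph{volume} is then $\vol F=[M:\pi F]$.
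\end{definition}

Every cell of $\cG(M)$ has a basic flat, and every flat of a term of $dc$ is a flat of $c$. So the cells whose basic flats all have volume at most $V$ span a subcomplex $\cG^{\le V}(M)$. Call a vector $v$ of a cell \emph{free} if $\pi v\in A$ and there is $\phi\in B$ such that $\phi\pi$ is $1$ on $v$ and zero on the spans of the other pieces. The cells with a free vector span a subcomplex of $\cG^{\le V}(M)$. Let $\overline\cG(M)$ be the quotient. The next two propositions are proved in Sections~\ref{sec:large} and~\ref{sec:small}.

\begin{proposition}\label{large}
For $M$ of any rank, $\cG(M)/\cG^{\le V}(M)$ is $k$-acyclic.
\end{proposition}

\begin{proposition}\label{small}
If $n\ge n_0+4\log_2\iota(A,B)$, then $\overline\cG(M)$ is $k$-acyclic.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{exact}]
Choose a generator $v_\ell$ of each line. Multiplication by $[v_\ell]$ maps $\cG^{\le V}(W)$ to $\cG^{\le V}(\ell\oplus W)$, so we can form a total complex $\cK(\cG^{\le V})$. By Lemma~\ref{theta} and Proposition~\ref{large}, the map $\theta\colon\cK(\cG^{\le V})\to\cK(\Sh)$ has $k$-acyclic cone. By Lemma~\ref{koszul}, the composite $\cK(\cG^{\le V})\to\overline{\Sh}(M)$ is therefore onto on homology in degrees at most $k$. It factors through $\overline\cG(M)$, because $\theta$ sends a cell with a free vector to a combination of monomials with a free line. Hence $\overline{\Sh}(M)$ is $k$-acyclic by Proposition~\ref{small}, and Lemma~\ref{koszul} completes the proof.
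\end{proof}

\section{The graded pieces of the volume filtration}

Well-order the rank $n$ submodules of $M\oplus Y$ on which $\pi$ is injective, in a way that refines the order by volume. Filter $\cG(M)$ by the largest basic flat, and let $\cG_\Lambda$ be the graded piece for $\Lambda$. In this section, we fix $\Lambda$ and prove a cancellation lemma for $\cG_\Lambda$.

The \emph{walls} of a piece are the linear parts of its barycentric coordinates, taken up to sign. A vector has one wall. A simplex has one wall for each vertex, and passing to the cone at a vertex deletes that wall. If $c$ is a cell with span $E$, we regard the walls of each piece as elements of $E^*$ that vanish on the other pieces. The flats of $c$ are then the common kernels of sets of walls. Any linearly independent set of walls is part of a basis of $E^*$.

Suppose that $\Lambda$ is a flat of $c$, and write $\rk E=n+j$. For a wall $h$, let $\bar h$ be the functional on $M\otimes\K$ such that $\bar h\pi=h$ on $\Lambda$. In each piece, choose a base vertex in the face that contributes to $\Lambda$. Let $e_1,\dots,e_j$ be the edges from the base vertices to the vertices outside these faces. Put
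\[a(h)=\bigl(h(e_l)-\bar h(\pi e_l)\bigr)_{l=1}^j\in\K^j.\]
The wall belonging to the far vertex of $e_l$ gives the $l$th standard basis vector.

\begin{lemma}\label{gale}
The common kernel $F$ of walls $h_1,\dots,h_j$ is a basic flat if and only if $a(h_1),\dots,a(h_j)$ are linearly independent. In that case
\[\vol F/\vol\Lambda=|\det(a(h_1),\dots,a(h_j))|^{[\K:\Q]}.\]
In particular, if $c\in\cG_\Lambda$, then all minors of the matrix with rows $a(h)$ have absolute value at most $1$.
\end{lemma}
\begin{proof}
We compute the determinant of $(\pi,h_1,\dots,h_j)\colon E\to M\oplus R^j$ up to a unit. Subtracting $\bar h_i\pi$ from $h_i$ shows that it is $\det(\pi|_\Lambda)\det(a(h_1),\dots,a(h_j))$. It is zero if the $h_i$ are dependent. Otherwise they identify $E/F$ with $R^j$, and it is $\det(\pi|_F)$. The bound on smaller minors follows because the standard basis vectors are among the rows.
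\end{proof}

Call a piece of $c$, and its walls, \emph{inner} if its span lies in $\Lambda$, and \emph{outer} otherwise. Let $\Lambda_1$ be the span of the inner pieces. Then $\Lambda=\Lambda_0\oplus\Lambda_1$, where $\Lambda_0$ lies in the span of the outer pieces. The \emph{outer datum} $o$ of $c$ consists of its outer pieces together with $\Lambda_1$. Let $X_o\subset M$ be the set of images of the edges of the outer pieces.

Applying $d$ to an outer piece lowers the total degree of the outer symbols. Filtering by this degree therefore gives one graded piece for each outer datum. The degree of $c$ is $j$ plus its number of simplices, so only outer data with $j\le k$ matter for $k$-acyclicity. Fix such an $o$. It has at most $k$ pieces, and so $\rk\Lambda_0\le kD$.

We write $T$ for a cell with span $\Lambda_1$, and $h$ in place of $\bar h$ for $h\in\Lambda_1^*$. The degree of $T$ is its number of simplices. The only terms of its differential that survive are those that replace a simplex by one of its cones. In the other direction, suppose that $v_1,\dots,v_b$ are vectors of $T$ with chosen signs and dual walls $h_1,\dots,h_b$, where $2\le b\le D$. We may \emph{merge} them into the simplex $(0,v_1,\dots,v_b)$. This keeps all the old walls and adds the wall $h_1+\dots+h_b$.

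\begin{definition}
Let $X\subset M$ be finite. Write $\rk X$ for the dimension of its $\K$-span modulo that of $\pi\Lambda_0$. Call $h\in\Lambda_1^*$ \emph{$X$-small} if $|h(x)|\le\eps$ for all $x\in X$.

A \emph{family} is a set $\cT$ of cells with span $\Lambda_1$ that is closed under replacing a simplex by a cone. It spans a complex $\Z\cT$. The family is \emph{$X$-stable} if $|h(x)|\le2$ for all walls $h$ of its members and all $x\in X$, and if it is closed under merges whose new wall is $X$-small.
\end{definition}

\begin{lemma}\label{stable}
Let $\cT_o$ be the family of inner parts of the cells of $\cG_\Lambda$ with outer datum $o$. Then $\cT_o$ is $X_o$-stable, and $\rk X_o\le k$.
\end{lemma}
\begin{proof}
Modulo $\Lambda_0$, each outer edge is $0$, $\pm e_l$ or $e_l-e_{l'}$. For an inner wall we have $a(h)=(-h(\pi e_l))_l$. So the bounds on $\rk X_o$ and $|h(x)|$ follow from Lemma~\ref{gale}. After a merge, any new basic flat is cut out by a set of walls that includes the new wall $h$. If $h$ is $X_o$-small, expanding along the row $a(h)$ bounds the corresponding determinant by $j\eps<1$. Thus $\Lambda$ is still the largest basic flat.
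\end{proof}

\begin{lemma}\label{pigeon}
Suppose $\rk X\le3k$, and let $h_1,\dots,h_D$ be walls of a member of an $X$-stable family. Sort the subsets of $\{1,\dots,D\}$ into at most $2D\cdot2^{D/2}$ classes. Then some class contains subsets $I\ne I'$ such that $\sum_Ih_i-\sum_{I'}h_i$ is $X$-small.
\end{lemma}
\begin{proof}
Evaluation on $X$ sends the subset sums to a ball of radius $2D$ in a real vector space of dimension at most $6k$, with the supremum norm. By comparing volumes, at most $(1+4D/\eps)^{6k}$ points of this ball have pairwise distances greater than $\eps$. By the choice of $D$, some class has more elements than this.
\end{proof}

Suppose we are given $X$ and a \emph{weight} $\wt(v,h)\in\Z_{\ge0}$ for each possible vector $v$ with wall $h$, independent of signs. The weight of a set of vectors in a cell is the sum of their weights. Call a simplex of $T$ \emph{active} if it has a vertex, its \emph{apex}, with the following properties:
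\begin{itemize}
\item the wall belonging to the apex is $X$-small;
\item the cone at the apex has strictly greater weight than each of the other cones;
\item the cone at the apex contains no vector of weight zero.
\end{itemize}
Let $T^\circ$ be the result of replacing each active simplex of $T$ by the cone at its apex. A merge is \emph{active} if it produces an active simplex with apex $0$.

\begin{lemma}\label{cancel}
Let $\cT$ be an $X$-stable family, and let $\cT'\subset\cT$ be a family with the following properties.
\begin{enumerate}
\item If $T\in\cT$ and $T^\circ\in\cT'$, then $T\in\cT'$.
\item If $T\in\cT\setminus\cT'$ has degree at most $k$, then any set of at most $2kD$ vectors of $T$ is avoided by some active merge in $T$.
\end{enumerate}
Then $\Z\cT/\Z\cT'$ is $k$-acyclic.
\end{lemma}
\begin{proof}
Filter first by the number of inactive simplices, and then by the weight of the vectors of $T^\circ$. Replacing an inactive simplex by a cone lowers the first number. Replacing an active simplex by the cone at a vertex other than its apex preserves the first and lowers the second. The remaining terms of the differential preserve $T^\circ$.

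So there is one graded piece for each $T_0\in\cT\setminus\cT'$ without active simplices. Let $G$ be the graph whose vertices are the active merges in $T_0$, with two merges adjacent if they use disjoint sets of vectors. By stability and (1), the graded piece is the augmented chain complex of the clique complex of $G$, up to signs. A clique with $p$ vertices has degree $\deg T_0+p$.

We may assume $\deg T_0\le k$. By (2), any set of at most $2k$ vertices of $G$ has a common neighbor. The clique complex of such a graph has vanishing reduced homology in dimensions at most $k-1$ \cite{Me,Ka}. Hence the graded piece is $k$-acyclic.
\end{proof}

\section{Flats of large volume}\label{sec:large}

In this section, we prove Proposition~\ref{large}. Assume that $\vol\Lambda>V$, and fix an outer datum $o$ with $j\le k$.

\begin{definition}
A nonzero $w\in M$ is \emph{short for $(T,X)$} if
\begin{itemize}
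\item $|h(w)|\le\mu$ for every wall $h$ of $T$;
\item $|h(w)|\le\eps$ for every wall $h$ of $T$ that is not $X$-small;
\item $|\bar h(w)|\le\eps$ for every outer wall $h$.
\end{itemize}
The \emph{support} of $w$ is the set of walls $h$ of $T$ with $|h(w)|>\eps$.
\end{definition}

\begin{lemma}\label{short}
If $\deg T\le k$ and at most $r$ walls of $T$ fail to be $X$-small, then some $w$ is short for $(T,X)$.
\end{lemma}
\begin{proof}
The edges in $\Lambda$ at the base vertices give a basis of $\pi\Lambda$. In these coordinates, each $\bar h$ is up to sign a sum of at most $D$ coordinates belonging to its own piece. Mark the coordinates that belong to outer pieces, to inner simplices, or to inner vectors whose wall is not $X$-small. At most $r+2kD$ coordinates are marked.

We can divide $\K/R$ into at most $(4D/\eps)^2$ sets of diameter at most $\eps/D$. Since $|M/\pi\Lambda|>V$, some nonzero class in $M/\pi\Lambda$ has all marked coordinates within $\eps/D$ of $R$. It has a representative whose marked coordinates have absolute value at most $\eps/D$ and whose other coordinates have absolute value at most $\mu$. This representative is short.
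\end{proof}

For a family $\cT$, let $\cC^+(\cT,X)$ be spanned by the pairs $(T,\tau)$, where $T\in\cT$ and $\tau$ is a finite, possibly empty, set of elements that are short for $(T,X)$. The degree is $\deg T+|\tau|$. The differential is that of the tensor product of $\Z\cT$ with an augmented simplicial chain complex. Let $\cC(\cT,X)$ be the subcomplex in which the elements of $\tau$ have pairwise disjoint supports.

\begin{lemma}\label{cones}
Let $\cT$ be $X$-stable, and let $q\le k$ satisfy $\rk X+2q\le3k$. Then $\cC(\cT,X)$ is $q$-acyclic.
\end{lemma}
\begin{proof}
We use induction on $q$. There is nothing to prove if $q<0$.

\smallskip\noindent\textbf{Step 1.} \emph{The complex $\cC^+=\cC^+(\cT,X)$ is $q$-acyclic.}

Call a wall \emph{big} if it is not $X$-small. Consider the subcomplex in which $T$ has at most $r$ big walls, and filter it by $\deg T$. The graded piece for $T$ is the shifted augmented chain complex of the simplex on all short elements. It is acyclic for $\deg T\le k$, by Lemma~\ref{short}. So this subcomplex is $k$-acyclic.

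Filter the quotient by $|\tau|$. Let $\cT_\tau$ consist of the $T\in\cT$ such that every element of $\tau$ is short for $(T,X)$. This family is $(X\cup\tau)$-stable. Let $\cT'\subset\cT_\tau$ consist of the cells with at most $r$ big walls. The graded piece for $\tau$ is $\Z\cT_\tau/\Z\cT'$ shifted by $|\tau|$. We may therefore assume $|\tau|\le q$, so that $\rk(X\cup\tau)\le3k$.

We apply Lemma~\ref{cancel} for the set $X\cup\tau$, with $\wt(v,h)=1$ if $h$ is big and $\wt(v,h)=0$ otherwise. Condition (1) holds because $T$ and $T^\circ$ have the same big walls. For (2), at most $k(D+1)$ walls of $T$ belong to simplices. So after we discard $2kD$ vectors, at least $D$ vectors with big walls remain. By Lemma~\ref{pigeon}, a nonempty signed subsum of these $D$ walls is $(X\cup\tau)$-small. It has at least two terms and defines an active merge.

\smallskip\noindent\textbf{Step 2.} \emph{The quotient $\cC^+/\cC(\cT,X)$ is $(q+1)$-acyclic.}

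This is a bad simplex argument in the sense of \cite{HV}. For $(T,\tau)$, let $\beta$ be the set of elements of $\tau$ whose support meets the support of another element of $\tau$. The differential can only shrink $\beta$. Filter the quotient by $b=|\beta|$, and note that $b\ge2$.

Define $\cT_\beta$ as in Step 1. Let $\cT_\beta^0\subset\cT_\beta$ consist of the cells for which some element of $\beta$ has support disjoint from the supports of all the others. Both families are $(X\cup\beta)$-stable. Sending $(T,\tau)$ to $(T,\tau\setminus\beta)$ identifies the graded piece for $\beta$ with
\[\cC(\cT_\beta,X\cup\beta)/\cC(\cT_\beta^0,X\cup\beta),\]
shifted by $b$. Since $b\ge2$, we have $q+1-b<q$ and
\[\rk(X\cup\beta)+2(q+1-b)\le\rk X+2q\le3k.\]
By induction, both complexes in this quotient are $(q+1-b)$-acyclic. So the graded piece is $(q+1)$-acyclic.

\smallskip
The lemma follows from the two steps and the long exact sequence in homology.
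\end{proof}

\begin{proof}[Proof of Proposition~\ref{large}]
It suffices to show that every cycle $z\in\cG_\Lambda$ of degree at most $k$ is a boundary. Write $Y=Y_0\oplus Y_1$ so that $\Lambda$ and the cells of $z$ lie in $M\oplus Y_0$, and so that $Y_1$ has a basis $(y_w)$ indexed by the nonzero $w\in M$.

Let $c$ be a cell of $\cG_\Lambda$ in $M\oplus Y_0$, with outer datum $o$ and inner part $T$. Let $\tau$ be a finite set of elements that are short for $(T,X_o)$ and have pairwise disjoint supports. Let $c_\tau$ be the cell obtained by adding the vectors $w+y_w$ for $w\in\tau$.

The cells $c_\tau$ span a complex $\cC$, in which we discard the terms of $d$ that do not have $\Lambda$ as a flat. Indeed, when we pass to a term of $dc$, no new functional $\bar h$ appears, inner walls remain inner, and $X_o$ can only shrink. Filtering by the outer datum of $c$ gives shifts of the complexes $\cC(\cT_o,X_o)$. So $\cC$ is $k$-acyclic by Lemmas~\ref{stable} and~\ref{cones}. It remains to check that the cells $c_\tau$ of degree at most $k+1$ belong to $\cG_\Lambda$.

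Consider a basic flat of such a cell that contains exactly $t\ge1$ of the added vectors. After shrinking $\tau$, we may assume $|\tau|=t$. Put $s=j+t\le k+1$. By Lemma~\ref{gale}, we must bound the determinant of an $s\times s$ matrix with rows
\[\bigl(a(h),\,(-\bar h(w))_{w\in\tau}\bigr),\]
where the $h$ are walls of $c$. By the conditions on $\tau$, each row is the sum of a main term and an error term with entries of absolute value at most $\eps$. The main term is either $(a(h),0)$, or $(0,\lambda u)$ with $u$ a standard basis vector and $|\lambda|\le\mu$.

Any determinant whose rows are main terms or standard basis vectors has absolute value at most $1$, again by Lemma~\ref{gale}. If all its rows are main terms, the bound improves to $\mu^t$. By multilinearity, our determinant has absolute value at most
\[\mu+(1+s\eps)^s-1\le\mu+e^{1/20}-1<1.\]
So the flat has smaller volume than $\Lambda$, as required.
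\end{proof}

\section{Flats of small volume}\label{sec:small}

In this section, we prove Proposition~\ref{small}. We need a way of approaching zero in a finite abelian group.

\begin{lemma}\label{bohr}
A finite abelian group $H$ has symmetric subsets $H=N_0\supset N_1\supset\cdots$ with the following properties.
\begin{enumerate}
\item $N_s=0$ for some $s\le\log_2|H|$, and for all larger $s$.
\item $N_s$ is a union of four sets, each with all its differences in $N_{s+1}$.
\item For $t\ge0$, the sums of at most $D$ elements of $N_s$ lie in a union of $2D\cdot4^t$ sets, each with all its differences in $N_{s+t}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose a composition series $H=H_0\supset H_1\supset\cdots$ and characters $\chi_a\colon H_a\to\mathbb R/\Z$ with kernel $H_{a+1}$, of prime order $p_a$. List the sets
\[\{x\in H_a\mid |\chi_a(x)|\le2^{-u}\},\qquad 1\le u\le\lfloor\log_2p_a\rfloor,\]
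in lexicographic order of $(a,u)$, followed by copies of $0$. This gives (1). The same formula with $u=\lfloor\log_2p_a\rfloor+1$ defines $H_{a+1}$. So we obtain (2), and the case $t=0$ of (3), by subdividing an interval. A set with differences in $N_s$ lies in a translate of $N_s$, so repeated use of (2) gives (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{small}]
Filter by $\Lambda$ and then by the outer datum $o$. We have $\vol\Lambda\le V$, and we may assume $j\le k$. Put $X=X_o$. A free vector lies in every basic flat, so it is inner. An inner vector $v$ with wall $h$ is free if and only if
\[\pi v\in A,\qquad h\in B,\qquad h(X)=0.\]
Let $\cT'\subset\cT_o$ consist of the cells with such a vector. We will apply Lemma~\ref{cancel} to show that $\Z\cT_o/\Z\cT'$ is $k$-acyclic.

Apply Lemma~\ref{bohr} to $(\pi\Lambda)^*/B$ and to $M/A$. We obtain chains $(N_s)$ and $(N'_s)$, which reach zero at indices $s_0\le\log_2(V[M^*:B])$ and $s_1\le\log_2[M:A]$. Put $t=D/4$ and $L=\lceil s_0/t\rceil+1$.

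Define the \emph{level} $\lambda(h)$ to be $L$ if $h\in B$ and $h(X)=0$. Otherwise let it be the largest $i<L$ such that the class of $h$ lies in $N_{it}$. Let $s(v)$ be the largest $s\le s_1$ such that the class of $\pi v$ lies in $N'_s$. Set
\[\wt(v,h)=\begin{cases}(s_1+1)(L-\lambda(h))&\text{if }\lambda(h)<L,\\ s_1-s(v)&\text{if }\lambda(h)=L.\end{cases}\]
The vectors of weight zero are exactly the free ones, so condition (1) of Lemma~\ref{cancel} holds.

For (2), let $T\in\cT_o\setminus\cT'$ have degree at most $k$. It has at least $n-2kD$ vectors. After we discard $2kD$ of them, the number left is at least
\[n-4kD>4s_0+4s_1+2D>LD+4s_1.\]
So one of the following cases occurs among the remaining vectors.

\smallskip\noindent\textbf{Case 1.} \emph{There are $D$ vectors whose walls have the same level $i<L$.}

By Lemmas~\ref{bohr}(3) and~\ref{pigeon}, a nonempty signed subsum $h$ of these walls is $X$-small and has class in $N_{(i+1)t}$. We claim that $\lambda(h)>i$. This is clear if $i<L-1$. If $i=L-1$, then $h\in B$. Its values on $X$ then lie in $R$ and have absolute value less than $1$, so they vanish. In particular, $h$ has at least two terms and defines a merge. In each other cone of the resulting simplex, one wall of level $i$ is replaced by $h$. This lowers the weight, so the merge is active.

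\smallskip\noindent\textbf{Case 2.} \emph{More than $4s_1$ vectors have walls of level $L$.}

None of them is free, so five of them have the same value $s(v)=s<s_1$. By Lemma~\ref{bohr}(2), two of these satisfy $s(v_1-v_2)>s$. All three walls of the triangle $(0,v_1,v_2)$ have level $L$. Its other cones are $\{v_1,v_1-v_2\}$ and $\{v_2,v_1-v_2\}$, which have smaller weight. So this merge is active.
\end{proof}

This completes the proof of Theorem~\ref{exact}.

\section{Subgroups of small index}

For $u\in M$ and $h\in M^*$ with $h(u)=0$, let $t(u,h)$ be the transvection $x\mapsto x+h(x)u$. Say that $\Gamma\le\SL(M)$ is \emph{of type $(A,B)$} if it preserves $A$ and $B$ and contains every $t(u,h)$ with $u\in A$ and $h\in B$. In this section, we prove the following.

\begin{proposition}\label{type}
Let $\Gamma\le\SL(M)$ have index $m$, and suppose that $n\ge15$ and $n\ge18\sqrt{\log_2m}$. Then $\Gamma$ is of type $(A,B)$ for some pair with $\iota(A,B)\le m^{80/n}$.
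\end{proposition}

We restrict a representation to an abelian unipotent subgroup, as in the theory of rank of Gurevich--Howe \cite{GH}. We also need an analogue of Flanders' theorem on spaces of matrices of bounded rank \cite{Fl}. We regard a character $N\otimes_RN'\to\Q/\Z$ as a pairing of the finitely generated $R$-modules $N$ and $N'$. Its left and right kernels are $R$-submodules of the same finite index, which we call its \emph{size}.

\begin{lemma}\label{flanders}
Let $\Xi$ be a finite group of characters of $N\otimes_RN'$, all of size at most $Q$. Then there are submodules of $N$ and $N'$, each of index at most $Q^2$, that pair to zero under every element of $\Xi$.
\end{lemma}
\begin{proof}
Start with $(A_0,B_0)=(N,N')$. As long as some $\chi_i\in\Xi$ is nonzero on $A_{i-1}\times B_{i-1}$, let $A_i$ and $B_i$ be the kernels of its restriction. The process stops at some $(A_t,B_t)$, and $[N:A_t]=[N':B_t]$. We show by descending induction on $i$ that some element of $\Xi$ has size at least $[A_i:A_t]^{1/2}$ on $A_i\times B_i$. The case $i=t$ is trivial, and the case $i=0$ proves the lemma.

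Suppose that $\psi$ has size $\rho$ on $A_i\times B_i$. Let $L$ and $L'$ be the left kernels of $\psi$ and $\psi+\chi_i$ on $A_{i-1}\times B_{i-1}$. Both lie in $P=\{u\in A_{i-1}\mid\psi(u,B_i)=0\}$, and $L\cap L'\subset A_i\cap P$. Also $[A_{i-1}:P]\ge[A_i:A_i\cap P]=\rho$. Therefore
\[[A_{i-1}:L][A_{i-1}:L']\ge[A_{i-1}:P][A_{i-1}:L\cap L']\ge\rho^2[A_{i-1}:A_i].\]
So one of $\psi$ and $\psi+\chi_i$ has size at least $\rho[A_{i-1}:A_i]^{1/2}$ on $A_{i-1}\times B_{i-1}$.
\end{proof}

\begin{lemma}\label{pair}
Let $N$ be a finitely generated free module, and let $A'\subset N$ and $B'\subset N^*$ be submodules whose quotients are generated by $a$ and $b$ elements. If $a+b<\rk N$, there are $u_0\in A'$ and $h_0\in B'$ with $h_0(u_0)=1$.
\end{lemma}
\begin{proof}
Modulo any maximal ideal, the images of $A'$ and $B'$ have codimensions at most $a$ and $b$, so they pair nontrivially. Hence the first elementary divisor of the pairing $A'\times B'\to R$ is a unit.
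\end{proof}

\begin{proof}[Proof of Proposition~\ref{type}]
Write $M=M_1\oplus M_2$ with both ranks at least $\lfloor n/2\rfloor$. Regard $U=M_1\otimes M_2^*$ as a unipotent subgroup of $\SL(M)$, and let $\Xi$ be the character group of $U/(U\cap\Gamma)$. Each $\chi\in\Xi$ occurs in the permutation representation on $\SL(M)/\Gamma$, and so do its $\SL(M_1)$-conjugates. Thus $\chi$ has at most $m$ conjugates.

Let $L$ be the left kernel of $\chi$. Choose a basis $u_1,\dots,u_a$ of $M_1$ that splits $M_1/L$ into cyclic modules of nonincreasing order. Add arbitrary combinations of the first $\lceil a/2\rceil$ basis vectors to each of the others. This produces at least $[M_1:L]^{\lfloor a/2\rfloor/2}\ge[M_1:L]^{n/10}$ conjugates. So $\chi$ has size at most $Q=m^{10/n}$.

Apply Lemma~\ref{flanders}, and repeat with $M_1$ and $M_2$ exchanged. We obtain $A_i\subset M_i$ and $B_i\subset M_i^*$ of index at most $Q^2$ such that $t(u,h)\in\Gamma$ whenever $u\in A_i$, $h\in B_{i'}$ and $i\ne i'$.

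The transvection $t(u,h)$ is additive in each variable, and
\begin{equation}\label{comm}
t(u,h)=[t(u,h_0),t(u_0,h)]\quad\text{if }h_0(u_0)=1\text{ and }h(u)=h_0(u)=h(u_0)=0.
\end{equation}
We have $4\log_2Q+2<\lfloor n/2\rfloor$. So for any $u$ and $h$, and for either $i$, Lemma~\ref{pair} provides $(u_0,h_0)\in A_i\times B_i$ with $h_0(u_0)=1$ and $h_0(u)=h(u_0)=0$. Taking this pair in the other summand, \eqref{comm} shows that $\Gamma$ contains the transvections with $(u,h)\in A_i\times B_i$. By additivity and a second use of \eqref{comm}, it contains all transvections with $u\in A_1\oplus A_2$ and $h\in B_1\oplus B_2$.

Among the pairs $(A,B)$ all of whose transvections lie in $\Gamma$, choose one with $\iota(A,B)$ minimal. Then $\iota(A,B)\le Q^8=m^{80/n}$. Let $(A',B')$ be a translate of this pair by an element of $\Gamma$. Suppose that $u+u'\in A+A'$ pairs to zero with $h+h'\in B+B'$. Since $2\log_2\iota(A,B)+4<n$, Lemma~\ref{pair} gives $u_0\in A\cap A'$ and $h_0\in B\cap B'$ with
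\[h_0(u_0)=1,\qquad h_0(u)=h_0(u')=h(u_0)=h'(u_0)=0.\]
By additivity and \eqref{comm}, we have $t(u+u',h+h')\in\Gamma$. Minimality now forces $A'=A$ and $B'=B$.
\end{proof}

\section{Vanishing of the codimension-\texorpdfstring{$k$}{k} cohomology}

In this section, we prove Theorems~\ref{thmA} and~\ref{thmB}.

\begin{theorem}\label{vanish}
Let $\Gamma\le\SL(M)$ be of type $(A,B)$, and put $n_1=n_0+4\log_2\iota(A,B)$. If $0\le q\le k$ and $n\ge n_1+(q+1)(k+2)$, then $\HH_q(\Gamma;\St(M))=0$.
\end{theorem}
\begin{proof}
For a splitting $(\sigma,W)$, let $\Gamma_W=\Gamma\cap\SL(W)$, where $\SL(W)$ acts trivially on the lines of $\sigma$. This group is normal in the stabilizer of the splitting. It is of type $(A\cap W,B\cap W^*)$, and this pair has the same value of $\iota$ as $(A,B)$.

We use induction on $q$. First suppose only that $n\ge n_1+(q+1)(k+2)-1$. By Shapiro's lemma, the hyperhomology spectral sequence for $\Gamma$ acting on $\cK_*(M;A,B)$ has
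\[E^1_{p,i}=\bigoplus_{[\sigma,W],\ |\sigma|=p}\HH_i(\Stab_\Gamma(\sigma,W);\St(W)),\]
where the sum is over orbits. It converges to zero in total degrees at most $k$, by Theorem~\ref{exact}.

For $p\le k+1$ we have $\rk W\ge n_1+q(k+2)$. So $\HH_i(\Gamma_W;\St(W))=0$ for $i<q$, by induction. The Hochschild--Serre spectral sequence then shows that $E^1_{p,i}=0$ for $i<q$, and that $\HH_q(\Gamma_W;\St(W))$ surjects onto the corresponding summand of $E^1_{p,q}$. Thus only $d^1$ can hit $E^1_{0,q}$. It follows that $\HH_q(\Gamma;\St(M))$ is generated by the images of the maps
\[[\ell]\cdot\colon\HH_q(\Gamma_W;\St(W))\longrightarrow\HH_q(\Gamma;\St(M))\]
for splittings $(\{\ell\},W)$.

Now let $n\ge n_1+(q+1)(k+2)$. Applying this twice, we see that $\HH_q(\Gamma;\St(M))$ is generated by the images of the maps
\[\alpha=[Rv][Rv']\cdot\colon\HH_q(\Gamma_W;\St(W))\longrightarrow\HH_q(\Gamma;\St(M))\]
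for splittings $(\{Rv,Rv'\},W)$. In $\St(Rv\oplus Rv')$ we have
\[[Rv][Rv']=[Rv][R(v+v')]+[R(v+v')][Rv'].\]
Each term on the right is the image of the left side under an elementary transvection of $Rv\oplus Rv'$. These transvections lie in $\Gamma$, fix $W$ pointwise, and commute with $\Gamma_W$. Since $\Gamma$ acts trivially on its own homology, each term induces $\alpha$. Hence $\alpha=2\alpha$, and $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Choose $C$ so that $Ck^2\log^2(2k)\ge n_0+(k+1)(k+2)$ for all $k$. By Proposition~\ref{type}, the group $\Gamma$ is of type $(A,B)$ with
\[4\log_2\iota(A,B)\le\frac{320\log_2m}{n}\le18\sqrt{\log_2m}.\]
Now apply Theorem~\ref{vanish}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The group $\Gamma_{0,n}(N)$ is of type $(A,B)$ for $A=\Z^n$ and $B=\{h\mid h(e_1)\in N\Z\}$. Here $\iota(A,B)=N$, so Theorem~\ref{vanish} applies.
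\end{proof}

\section{Connectivity of the common basis complex}

In this section, we prove Theorem~\ref{thmC}. Let $S$ be a finite set of lines spanning $M\otimes\K$. There is a unique finest decomposition $M=M_1\oplus\dots\oplus M_t$ such that each line of $S$ lies in some $M_i$, because the projections belonging to any two such decompositions commute. We call the $M_i$ the \emph{blocks} of $S$. Deleting a line can only refine the blocks. Let $I(M)$ be the quotient of $\Sh(M)$ by the monomials with more than one block. Let $c(M)\le\infty$ be the lowest degree in which $I(M)$ has homology.

Choose $f(k)=C_1k^2\log^2(2k)$ so that $f(k)\ge n_0$ for every $k\ge1$. This function is increasing and superadditive.

\begin{lemma}\label{indec}
If $n\ge2$, then $c(M)\ge1$ and $n\le f(c(M))$.
\end{lemma}
\begin{proof}
By Ash--Rudolph \cite{AR}, the module $\St(M)$ is generated by the monomials that come from bases of $M$. So $c=c(M)\ge1$.

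We prove the second claim by induction on $n$. Suppose that $n>f(c)$. Take $A=M$ and $B=M^*$, so that the free lines are the blocks of rank one. By Theorem~\ref{exact} and Lemma~\ref{koszul}, the complex $\overline{\Sh}(M)$ is $c$-acyclic. So the kernel of $\overline{\Sh}(M)\to I(M)$ has homology in degree $c-1$. Filtering this kernel by the number of blocks gives graded pieces $I(M_1)\otimes\dots\otimes I(M_t)$, with $t\ge2$ and all ranks at least $2$. By the K\"unneth formula, one of them has $\sum c(M_i)\le c-1$. Then $n\le\sum f(c(M_i))\le f(c)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $M=R^n$. After enlarging $C$, we may assume $n>f(k)+k+1$.

Replace $\St$ by $\Sh$ in the bar complex. The total complex has a basis of pairs consisting of a spanning set $S$ and an ordered partition of its set of blocks. Filter by the number $t$ of blocks. Up to signs, each graded piece is the tensor product of $I(M_1),\dots,I(M_t)$ with the complex of ordered partitions of a $t$-element set. The latter is the shifted augmented chain complex of a Coxeter sphere, with homology only in degree $t-1$. So if $\HH_i(C_*(n))\ne0$ for some $i\le k$, then $t-1+\sum_l c(M_l)\le k$ for some decomposition. Lemma~\ref{indec} gives $n\le t+f(k)\le k+1+f(k)$, a contradiction.

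Next let $\Delta$ be the simplicial complex of finite sets of lines that either fail to span $M\otimes\K$ or have more than one block. Since $\widetilde{\Sh}(M)$ is acyclic, we have $\widetilde\HH_{n+i-2}(\Delta)\cong\HH_i(I(M))$. This vanishes for $i\le k$ by Lemma~\ref{indec}. Any three lines form a simplex, so $\Delta$ is simply connected. Hence it is $(n+k-2)$-connected.

Let $\PD(M)$ be the poset of nonempty subsets of decompositions of $M$ into proper nonzero summands, ordered by refinement. Send a simplex of $\Delta$ to its set of blocks, taken inside the smallest summand containing it. This map is order-preserving. The preimage of $\PD(M)_{\le\{M_1,\dots,M_t\}}$ is the full simplex on the lines in $M_1\cup\dots\cup M_t$. So $\Delta\simeq\PD(M)$ by Quillen's fiber theorem. Finally, $\PD(M)\simeq\CB_n(R)$ by Br\"uck--Piterman--Welker \cite{BPW} (see also \cite[Theorem 2.8]{BMP}).
\end{proof}

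\end{document}
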